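\documentclass[12pt,twoside]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\prob}{\operatorname{Prob}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Character stiffness in characteristic two]
{Character stiffness of symplectic arithmetic groups in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

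\begin{document}

\begin{abstract}
A countable group is character stiff if, for every generating probability measure, every state on its full $C^*$-algebra that is stationary under conjugation is a trace. We prove that, for $n\geq2$, every arithmetic subgroup of $\Sp_{2n}$ over a global field of characteristic two is character stiff. For these higher-rank lattices, the conclusion of the Boutonnet--Houdayer theorem on stationary characters therefore holds for all random walks, with no assumption on moments, entropy or the Poisson boundary. They appear to be the first nonamenable character stiff groups. As applications, their stationary state simplices are Bauer, and each of their ergodic stationary actions is essentially free or finite. The characteristic matters: a proper principal congruence subgroup of $\Sp_{2n}(\F_q[t])$ is character stiff if and only if $q$ is even.
\end{abstract}

\maketitle

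\section{Introduction}

The traces of a countable group $\Gamma$ are the fixed points of conjugation on the state space of $C^*(\Gamma)$. A classical way to study fixed points is to study points that are fixed on average. Let $\mu\in\prob(\Gamma)$ be \emph{generating}, meaning that its support generates $\Gamma$ as a semigroup. A state $\varphi$, viewed as a normalized positive-definite function, is \emph{$\mu$-stationary} if
\[
 \varphi(x)=\sum_{g\in\Gamma}\mu(g)\varphi(g^{-1}xg),\qquad x\in\Gamma.
\]
We write $S_\mu(\Gamma)$ for the stationary states and $T(\Gamma)\subset S_\mu(\Gamma)$ for the traces.

Ben Ayun \cite{BA} proved that $S_\mu(\Gamma)$ is a Choquet simplex, and that its extreme points outside $T(\Gamma)$ generate factors of type~III. His work was motivated by forthcoming work of Hartman and Vigdorovich on amenable groups, and it leads to a basic question: for which groups are there no such points? We call $\Gamma$ \emph{character stiff} if
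\[
 S_\mu(\Gamma)=T(\Gamma)\qquad\text{for every generating }\mu\in\prob(\Gamma).
\]

Nilpotent groups are character stiff, because their bounded harmonic functions are constant. For nonamenable groups, the known results concern special measures. Boutonnet and Houdayer \cite[Theorem~A]{BH} proved that $S_\mu(\Gamma)=T(\Gamma)$ when $\Gamma$ is a lattice in a higher-rank simple Lie group and $\mu$ is a Furstenberg measure, one whose Poisson boundary is the flag manifold with its smooth measure. Bader, Boutonnet and Houdayer \cite{BBH} extended the underlying structure theorem to all local fields. These arguments pass from the lattice to the ambient group, and they do not apply to the simple random walk on a given Cayley graph.

The commutative version of the problem has a similar history. Furstenberg \cite{Fur} showed that, for his measures on $\SL_d(\Z)$, stationary measures on the torus are invariant. This was extended to finitely supported measures in \cite{BQ,BFLM}, and recently to all generating measures by Frisch and Vigdorovich \cite{FV}. However, Frisch and Vigdorovich also announce that $\SL_d(\Z)$, $d\geq3$, has a noninvariant stationary random subgroup for some measure. Thus the restriction on $\mu$ in \cite{BH} cannot simply be dropped. To our knowledge, no nonamenable group was known to be character stiff.

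We show that there are higher-rank lattices for which the restriction can be dropped entirely. The basic examples are $\Sp_{2n}(\F_q[t])$, with $q$ even, and its subgroups of finite index.

\begin{introthm}[Theorem~\ref{thm:main}]\label{intro:main}
Let $K$ be a global field of characteristic two, let $n\geq2$, and let $\Gamma\leq\Sp_{2n}(K)$ contain an arithmetic subgroup. Then $\Gamma$ is character stiff. For every generating $\mu$, the extreme points of $S_\mu(\Gamma)$ are the regular trace $\delta_1$ and the normalized characters of the finite-dimensional irreducible unitary representations.
\end{introthm}

The traces of these arithmetic groups were classified in \cite{BBH}. The new assertion is that every stationary state is a trace. Our proof uses neither that classification nor boundary theory. It has the following consequences.

\begin{introthm}[Corollary~\ref{cor:applications}]
Let $K$ and $n$ be as above, let $\Gamma\leq\Sp_{2n}(K)$ be arithmetic, and let $\mu$ be generating.
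\begin{enumerate}
\item $S_\mu(\Gamma)$ is a Bauer simplex.
\item If a unitary representation $\pi$ has no nonzero finite-dimensional subrepresentation, then for every $x\neq1$,
\[
 \Bigl\|\frac1N\sum_{m=0}^{N-1}\sum_{g\in\Gamma}\mu^{*m}(g)\,\pi(g^{-1}xg)\Bigr\|
 \xrightarrow[N\to\infty]{}0.
\]
\item Every ergodic $\mu$-stationary action on a standard probability space is essentially free or is carried by a finite orbit.
\end{enumerate}
\end{introthm}

The hypothesis on the characteristic cannot be removed.

\begin{introthm}[Theorem~\ref{thm:negative} and Corollary~\ref{cor:iff}]\label{intro:negative}
Let $k$ be a local field and let $n\geq2$. A lattice in $\Sp_{2n}(k)$ without elements of order two is not character stiff. Consequently, the principal congruence subgroup of $\Sp_{2n}(\F_q[t])$ defined by a nonzero proper ideal is character stiff if and only if $q$ is even.
\end{introthm}

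The source of Theorem~\ref{intro:main} is that, in characteristic two, any long root subgroup and any short root subgroup of $\Sp_{2n}$ generate a nilpotent group, whatever their relative position. This is known from the theory of mixed identities \cite{Tom,Gor}; see also the work of Bak and Stepanov \cite{BS}. We turn it into a statement about unitary representations. To each root subgroup we attach a projection, and we show that every long root projection commutes with every short root projection. A stationary state other than $\delta_1$ then forces three such projections to have a common vector in an ultrapower. Property~$(T)$ over polynomial rings \cite{EJK} converts this into a vector fixed by an arithmetic subgroup of a copy of $\Sp_4$, and a second use of stationarity enlarges $\Sp_4$ to $\Sp_{2n}$. The GNS factor is then of type~I, and Ben Ayun's dichotomy finishes the proof.

As in \cite{FV}, we exploit the random walk by finding arbitrarily large regions on which a bounded harmonic function is almost constant. The proof of Theorem~\ref{intro:negative} combines a ping-pong construction with the method of records of \cite{FHTV}, which was applied to spaces of subgroups in \cite{CGS}. The measure it produces has infinite support.

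\section{Preliminaries}

\subsection{Stationary states}
For a state $\varphi$ on $C^*(\Gamma)$, let $(\pi_\varphi,H_\varphi,\xi_\varphi)$ be its GNS triple, let $M_\varphi=\pi_\varphi(\Gamma)''$, and let $\omega_\varphi$ be the vector state of $\xi_\varphi$ on $M_\varphi$. We use the following results from \cite[Sections~4 and~5]{BA}.

\begin{prop}[Ben Ayun]\label{prop:BA}
Let $\mu$ be generating and let $\varphi\in S_\mu(\Gamma)$.
\begin{enumerate}
\item The state $\omega_\varphi$ is faithful, and is $\mu$-stationary for conjugation by $\pi_\varphi(\Gamma)$.
\item $\varphi$ is extreme in $S_\mu(\Gamma)$ if and only if $M_\varphi$ is a factor.
\item If $\varphi$ is extreme, then either $\varphi$ is a trace and $M_\varphi$ is finite, or $M_\varphi$ is of type~$\mathrm{III}$.
\end{enumerate}
\end{prop}

\subsection{Root elements in characteristic two}
Throughout, $n\geq2$, $K$ is a global field of characteristic two, and $V=K^{2n}$ carries a nondegenerate alternating form $\ip{\cdot}{\cdot}$. For orthogonal vectors $a,b$ and $r,s\in K$, define elements of $\Sp(V)$ by
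\[
 X_a(r)w=w+r\ip wa a,\qquad Y_{a,b}(s)w=w+s\ip wa b+s\ip wb a.
\]
Both $X_a$ and $Y_{a,b}$ are homomorphisms from the additive group of $K$. Conjugation by $g\in\Sp(V)$ takes them to $X_{ga}$ and $Y_{ga,gb}$. For $b,c\perp a$ and $\alpha,\beta\in K$, direct calculation gives
\begin{align}
 Y_{a,b+\alpha a}(s)&=Y_{a,b}(s),\label{eq:char2}\\
 X_{\alpha a+\beta b}(r)&=X_a(\alpha^2r)\,X_b(\beta^2r)\,Y_{a,b}(\alpha\beta r),\label{eq:plane}\\
 Y_{a,b}(s)\,Y_{a,c}(s)&=Y_{a,b+c}(s)\,X_a(\ip bc s^2).\label{eq:pencil}
\end{align}
The identity \eqref{eq:char2} is the essential feature of characteristic two. It implies that the images of $Y_{a,b}$ and $Y_{a,c}$ commute, since $Y_{a,b}(s)$ fixes $a$ and moves $c$ by a multiple of $a$. Also, the image of $X_c$ commutes with every element of $\Sp(V)$ that fixes $c$.

Suppose that $b$ is orthogonal to $a$ and to $c$, and put $\lambda=\ip ca$. Then $Y_{a,b}(s)c=c+\lambda sb$, so \eqref{eq:plane} gives
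\begin{equation}\label{eq:comm}
 [Y_{a,b}(s),X_c(r)]=Y_{c,b}(\lambda sr)\,X_b(\lambda^2s^2r).
\end{equation}
By the preceding remarks, the images of $Y_{c,b}$ and $X_b$ commute with the images of all four homomorphisms in \eqref{eq:comm}.

A symplectic basis $v_{\pm1},\dots,v_{\pm n}$, with $\ip{v_i}{v_{-i}}=1$, determines the root homomorphisms
\[
 x_{2\epsilon_i}=X_{v_i},\qquad x_{\epsilon_i+\epsilon_j}=Y_{v_i,v_j}\quad(j\neq\pm i),
\]
where $\epsilon_{-i}=-\epsilon_i$. The roots $2\epsilon_i$ are long and the others are short. If $\sigma$ is short, $\tau$ is long and $\sigma+\tau$ is a root, then \eqref{eq:comm} reads
\begin{equation}\label{eq:roots}
 [x_\sigma(s),x_\tau(r)]=x_{\sigma+\tau}(sr)\,x_{2\sigma+\tau}(s^2r).
\end{equation}
This holds over every commutative $\F_2$-algebra.

\subsection{Elementary and arithmetic subgroups}
Let $J$ be an ideal of a commutative ring $R$. We write $\Sp_{2n}(R,J)$ for the principal congruence subgroup, $E(J)$ for the group generated by the $x_\gamma(J)$ over all roots $\gamma$, and $E(R,J)$ for the normal closure of $E(J)$ in $E(R)$.

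A \emph{ring of integers} of $K$ is the ring $\OO$ of functions with no poles outside a given nonempty finite set of places. It is a finitely generated ring. A subgroup of $\Sp_{2n}(K)$ is \emph{arithmetic} if it is commensurable with $\Sp_{2n}(\OO)$ for some such $\OO$. This does not depend on the symplectic basis. Arithmetic subgroups are Zariski dense.

\begin{prop}\label{prop:known}
Let $R$, $J$ and $\OO$ be as above.
\begin{enumerate}
\item \cite[Theorems~1 and~2]{Vas} The group $E(R,J)$ contains $[E(R),\Sp_{2n}(R,J)]$. It is generated by the elements $x_{-\gamma}(t)x_\gamma(j)x_{-\gamma}(t)^{-1}$ with $t\in R$ and $j\in J$.
\item \cite[Theorem~1.1]{EJK} If $R$ is finitely generated, then $E(R)$ has property~$(T)$.
\item \cite{BMS} We have $E(\OO)=\Sp_{2n}(\OO)$, and every subgroup of finite index contains $\Sp_{2n}(\OO,\fa)$ for some nonzero ideal $\fa$.
\end{enumerate}
\end{prop}

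\section{Root projections and property $(T)$}

In this section $\OO$ is a ring of integers of $K$.

\begin{dfn}\label{dfn:e}
Let $\mathcal G\leq\widetilde{\mathcal G}$ be groups, and fix a unitary representation of $\mathcal G$. For a homomorphism $u\colon(\OO,+)\to\widetilde{\mathcal G}$, let $e(u)$ be the supremum of the projections onto the $u(\fa)$-fixed vectors, over all nonzero ideals $\fa$ with $u(\fa)\subset\mathcal G$. If there is no such ideal, put $e(u)=0$.
\end{dfn}

The supremum is directed, and it belongs to the von Neumann algebra of the representation. If the images of $u$ and $v$ commute, then so do $e(u)$ and $e(v)$. The next lemma shows that \eqref{eq:comm} is enough for the same conclusion. It is related to the angle estimates for Heisenberg groups in \cite{EJ}.

\begin{lem}\label{lem:heis}
Let $u,v,c,d\colon\OO\to\widetilde{\mathcal G}$ be homomorphisms. Assume that the images of $c$ and $d$ commute with the images of all four, and that
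\[
 [u(s),v(r)]=c(sr)\,d(s^2r),\qquad r,s\in\OO.
\]
Then $e(u)e(v)=e(v)e(u)\leq e(c)e(d)$.
\end{lem}

\begin{proof}
We may assume that $u(\fa),v(\fa)\subset\mathcal G$ for some nonzero ideal $\fa$. We omit the representation from the notation. Let $P$ and $Q$ be the projections onto the vectors fixed by $u(\fa)$ and by $v(\fa)$. For $s\in\fa$, let $R_s$ be the projection onto the vectors fixed by all $[u(s),v(r)]$ with $r\in\fa$. Put $z=e(c)e(d)$. The projections $R_s$ and $z$ commute with one another and with $u(\fa)$ and $v(\fa)$.

Let $s,t\in\fa$ be distinct and nonzero, and put $h=st(s+t)\neq0$. For $r\in\fa$,
\[
 [u(s),v(tr)]\,[u(t),v(sr)]=d(hr),\qquad
 [u(s),v(t^2r)]\,[u(t),v(s^2r)]=c(hr).
\]
Thus $c(h\fa),d(h\fa)\subset\mathcal G$ and $R_sR_t\leq z$. In other words, the projections $R_s(1-z)$, for $s\neq0$, are pairwise orthogonal.

For $s,r\in\fa$ we have
\[
 Qu(s)Q=Qu(s)v(r)Q=[u(s),v(r)]\,Qu(s)Q,
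\]
and hence $Qu(s)Q=R_sQu(s)QR_s$. The contractions $Qu(s)Q(1-z)$, for $s\neq0$, therefore act on pairwise orthogonal subspaces. If $W\subset\fa$ is a finite subgroup, then $P\leq|W|^{-1}\sum_{s\in W}u(s)$, so
\[
 \|PQ(1-z)\|^2\leq\frac1{|W|}\Bigl\|\sum_{s\in W}Qu(s)Q(1-z)\Bigr\|\leq\frac2{|W|}.
\]
Since $W$ can be arbitrarily large, $PQ(1-z)=0$. Shrinking $\fa$ gives $e(u)e(v)(1-z)=0$.

On the vectors fixed by $c(\fb)$ and $d(\fb)$, where $\fb\subset\fa$ is a nonzero ideal, the groups $u(\fb)$ and $v(\fb)$ commute. Hence $e(u)$ and $e(v)$ commute on the range of $z$, and the lemma follows.
\end{proof}

A vector in the range of $e(u)$ is almost fixed by $u(\fa)$ for small $\fa$, but we have no control on $\fa$. We therefore need a Kazhdan constant that is independent of the ideal.

\begin{lem}\label{lem:index}
Let $I$ be an ideal of finite index in a finitely generated commutative $\F_2$-algebra $R$. Then $E(I)$ has finite index in $E(R)$. In particular, it has property~$(T)$.
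\end{lem}

\begin{proof}
Let $J$ be the additive span of the elements $s^2r$ with $s,r\in I$. It is an ideal containing a power of $I$, so it has finite index. By \eqref{eq:roots}, every $x_\gamma(j)$ with $j\in J$ is a product of elements $x_\delta(i)$ with $i\in I$ and $\delta\neq\gamma$. By the Chevalley commutator formula, conjugation by $x_{-\gamma}(R)$ takes each such factor into $E(I)$. Proposition~\ref{prop:known}(1) now gives $E(R,J)\subset E(I)$. It also shows that the center of $E(R)/E(R,J)$ has finite index. This quotient has property~$(T)$, so it is finite.
\end{proof}

\begin{lem}\label{lem:uniform}
There are $d\geq1$, $\varepsilon>0$ and a finite set $\Omega\subset\OO$, depending only on $\OO$ and $n$, with the following property. Let $y\in K^\times$, and let $\Gamma\leq\Sp_{2n}(K)$ contain
\[
 \Sigma_y=\{x_\gamma(y^jr):\gamma\text{ a root},\ 1\leq j\leq d,\ r\in\Omega\}.
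\]
If a unitary representation of $\Gamma$ has a unit vector moved by less than $\varepsilon$ by every element of $\Sigma_y$, then some arithmetic subgroup contained in $\Gamma$ fixes a nonzero vector.
\end{lem}

\begin{proof}
Let $r_0=1,r_1,\dots,r_m$ generate the ring $\OO$. Put $R=\F_2[t_0,\dots,t_m]$ and $I=(t_0,\dots,t_m)$. By Lemma~\ref{lem:index}, $E(I)$ has property~$(T)$. It is therefore generated by finitely many elements $x_\gamma(f)$, with $f$ a nonconstant monomial. Let $\varepsilon$ be a Kazhdan constant for this set.

Define $\theta_y\colon R\to K$ by $\theta_y(t_i)=yr_i$. It takes a monomial of degree $j$ to $y^jr$, with $r\in\OO$ independent of $y$. We can thus choose $d$ and $\Omega$ so that $\theta_y$ takes our generating set into $\Sigma_y$ for every $y$. Under the hypothesis of the lemma, $E(\theta_y(I))$ is contained in $\Gamma$ and fixes a nonzero vector.

The finitely generated ring $\theta_y(R)$ has fraction field $K$. Its integral closure $\OO'$ is a ring of integers of $K$ and is a finite module over it. Hence $\theta_y(R)$ contains a nonzero ideal $\fb$ of $\OO'$, and $\theta_y(I)\supset y\fb$. The group $E(y\fb)$ is arithmetic by Lemma~\ref{lem:index} and Proposition~\ref{prop:known}(3).
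\end{proof}

\section{Transverse elements and invariant vectors}\label{sec:transverse}

In this section and the next, $\Gamma\leq\Sp(V)$ contains an arithmetic subgroup. By Proposition~\ref{prop:known}(3), we can fix a ring of integers $\OO$ and linearly independent orthogonal vectors $a,b\in V$ such that the homomorphism
\[
 z\colon\OO^2\to\Sp(V),\qquad z(r,s)=X_a(r)Y_{a,b}(s),
\]
takes values in $\Gamma$. We also fix finite subgroups $W_1\subset W_2\subset\cdots$ with union $\OO^2$.

We call $x\in\Sp(V)$ \emph{transverse} if
\[
 \ip a{xa}\neq0\qquad\text{and}\qquad
 \det\begin{pmatrix}\ip a{xa}&\ip a{xb}\\ \ip b{xa}&\ip b{xb}\end{pmatrix}\neq0.
\]
This is a Zariski open condition. For a nondegenerate subspace $V_0\subset V$, we let $\Sp(V_0)$ act trivially on $V_0^\perp$. The following proposition is the main step of the paper. It involves no random walk.

\begin{prop}\label{prop:key}
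Let $(\pi,H)$ be a unitary representation of $\Gamma$ and let $\xi\in H$ be a unit vector. Assume that there are $c>0$ and transverse elements $g_k\in\Gamma$ with
\[
 \Bigl|\frac1{|W_k|}\sum_{w\in W_k}\bigl\langle\pi(z(w)^{-1}g_kz(w))\xi,\xi\bigr\rangle\Bigr|\geq c
 \qquad\text{for all }k.
\]
Then there are a nondegenerate four-dimensional subspace $V_0\subset V$ and an arithmetic subgroup of $\Sp(V_0)$, contained in $\Gamma$, which fixes a nonzero vector of $H$.
\end{prop}

\begin{proof}
\emph{Step 1: passing to an ultrapower.}
Let $\Gamma\times\OO^2$ act on $H\otimes\ell^2(\OO^2)$ by $\pi$ and the regular representation. Consider the unit vectors
\[
 \zeta_k=|W_k|^{-1/2}\sum_{w\in W_k}\pi(z(w))\xi\otimes\delta_w,
 \qquad \eta_k=(\pi(g_k)\otimes1)\zeta_k.
\]
For $w\in W_k$, the first is fixed by $(z(w),w)$ and the second by $(g_kz(w)g_k^{-1},w)$. The hypothesis says that $|\ip{\eta_k}{\zeta_k}|\geq c$.

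Fix a free ultrafilter $\mathcal U$ on $\N$. The group $\mathcal G=\Gamma^{\N}\times\OO^2$ acts on the ultrapower of $H\otimes\ell^2(\OO^2)$ along $\mathcal U$. We use Definition~\ref{dfn:e} with $\widetilde{\mathcal G}=\Sp(V)^{\N}\times\OO^2$.

Put $a_k'=g_ka$ and $\lambda_k=\ip a{a_k'}\neq0$. Choose
\[
 b_k\in b+Ka\ \text{ with }\ b_k\perp a_k',\qquad
 b_k'\in g_kb+Ka_k'\ \text{ with }\ b_k'\perp a.
\]
Transversality gives $\nu_k=\ip{b_k}{b_k'}\neq0$. By \eqref{eq:char2}, we have $Y_{a,b}=Y_{a,b_k}$ and $g_kY_{a,b}g_k^{-1}=Y_{a_k',b_k'}$. From now on we drop the index $k$, and read formulas as identities between sequences. Define
\begin{align*}
 A&=e\bigl(r\mapsto(X_a(r),(r,0))\bigr),&
 B&=e\bigl(s\mapsto(Y_{a,b}(s),(0,s))\bigr),\\
 A'&=e\bigl(r\mapsto(X_{a'}(r),(r,0))\bigr),&
 B'&=e\bigl(s\mapsto(Y_{a',b'}(s),(0,s))\bigr).
\end{align*}
The projections $A,B$ commute and fix $(\zeta_k)$. The projections $A',B'$ commute and fix $(\eta_k)$. Hence $ABA'B'\neq0$.

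\emph{Step 2: three commuting projections.}
Put
\[
 C=e\bigl(r\mapsto(X_b(\lambda^2r),0)\bigr).
\]
It commutes with $A$, $B$ and $A'$, since the corresponding groups fix $b$. The factor $\OO^2$ is central in $\widetilde{\mathcal G}$, so it does not affect commutators. Thus \eqref{eq:comm} and Lemma~\ref{lem:heis} give $BA'=A'B\leq C$, and
\[
 0\neq ABA'B'=ABCA'B'=B(ACB')A'.
\]
Since $a\perp b'$ and $b\perp a'$, the same lemma shows that $B'$ commutes with $A$ and with $C$. So $ACB'$ is a nonzero projection. Let $\theta=(\theta_k)$ be a vector in its range, with every $\theta_k$ a unit vector.

\emph{Step 3: generating all roots.}
The vectors
\[
 v_1=a,\qquad v_{-1}=\lambda^{-1}a',\qquad v_2=(\lambda\nu)^{-1}b,\qquad v_{-2}=\lambda b'
\]
form a symplectic basis of a four-dimensional subspace $V_k$. With $y=\lambda^4\nu^2$, we have
\[
 X_a(r)=x_{2\epsilon_1}(r),\qquad Y_{a',b'}(s)=x_{-\epsilon_1-\epsilon_2}(s),
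 \qquad X_b(\lambda^2r)=x_{2\epsilon_2}(yr).
\]
Say that a pair $(\gamma,j)$ is \emph{good} if $\theta$ is fixed by the projection $e\bigl(r\mapsto(x_\gamma(y^jr),\iota(r))\bigr)$ for some homomorphism $\iota\colon\OO\to\OO^2$, which is required to be zero when $j\geq1$. By Step~2, the pairs
\[
 (2\epsilon_1,0),\qquad(-\epsilon_1-\epsilon_2,0),\qquad(2\epsilon_2,1)
\]
are good. Suppose that $\sigma,\tau$ are as in \eqref{eq:roots}, and that $(\sigma,i)$ and $(\tau,j)$ are good. By Lemma~\ref{lem:heis}, the pairs $(\sigma+\tau,i+j)$ and $(2\sigma+\tau,2i+j)$ are then good, with $\iota=0$. In particular, $(\epsilon_1-\epsilon_2,0)$ is good. For $j\geq1$ we have the implications
\[
\begin{array}{llcl}
 (-\epsilon_1-\epsilon_2,0),&(2\epsilon_2,j)&\Longrightarrow&(\epsilon_2-\epsilon_1,j),\ (-2\epsilon_1,j),\\
 (\epsilon_1-\epsilon_2,0),&(2\epsilon_2,j)&\Longrightarrow&(\epsilon_1+\epsilon_2,j),\ (2\epsilon_1,j),\\
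 (-\epsilon_1-\epsilon_2,0),&(2\epsilon_1,j)&\Longrightarrow&(\epsilon_1-\epsilon_2,j),\ (-2\epsilon_2,j),\\
 (\epsilon_1-\epsilon_2,0),&(-2\epsilon_1,j)&\Longrightarrow&(-\epsilon_1-\epsilon_2,j),\\
 (\epsilon_2-\epsilon_1,1),&(2\epsilon_1,j-1)&\Longrightarrow&(2\epsilon_2,j+1).
\end{array}
\]
By induction, $(\gamma,j)$ is good for all eight roots $\gamma$ of $\Sp_4$ and all $j\geq1$.

\emph{Step 4: returning to $\pi$.}
Take $d,\varepsilon,\Omega$ from Lemma~\ref{lem:uniform} for $\Sp_4$. By Step~3 there is a nonzero ideal $\fa$ such that, for every $\gamma$ and $1\leq j\leq d$, the elements of $x_\gamma(y^j\fa)$ lie in $\Gamma^\N$ and move $\theta$ by less than $\varepsilon$. Choose $0\neq t\in\fa$. Since $\Omega$ is finite, for $\mathcal U$-almost every $k$ the set $\Sigma_{ty_k}\subset\Gamma\cap\Sp(V_k)$ moves $\theta_k$ by less than $\varepsilon$. For such $k$, Lemma~\ref{lem:uniform} gives an arithmetic subgroup of $\Sp(V_k)$, contained in $\Gamma$, which fixes a nonzero vector of $H\otimes\ell^2(\OO^2)$. It acts trivially on the second factor, so it fixes a nonzero vector of $H$.
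\end{proof}

\section{The classification of stationary states}

We keep the notation of Section~\ref{sec:transverse}. Fix a generating measure $\mu\in\prob(\Gamma)$ and an extreme point $\varphi\neq\delta_1$ of $S_\mu(\Gamma)$. We drop the subscript $\varphi$ from $\pi,H,\xi,M$ and $\omega$. By Proposition~\ref{prop:BA}, $M$ is a factor and $\omega$ is faithful. For $m\in M$ and $g\in\Gamma$, write $m^g=\pi(g)^*m\pi(g)$.

\begin{lem}\label{lem:dense}
The following subsets of $\Gamma$ are Zariski dense in $\Sp(V)$.
\begin{enumerate}
\item The set $\{g:\operatorname{Re}\omega(m^{gf})>c\text{ for all }f\in F\}$, whenever $F\subset\Gamma$ is finite, $m\in M$ and $c<\operatorname{Re}\omega(m)$.
\item The set $\{g:qe^g\neq0\}$, whenever $e,q\in M$ are nonzero projections.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The bounded function $h(g)=\operatorname{Re}\omega(m^g)$ satisfies $h(g)=\sum_f\mu(f)h(gf)$. Choose $g_k$ with $h(g_k)\to\sup h$. For every $f\in\Gamma$ and $j\geq1$,
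\[
 \mu^{*j}(f)\bigl(\sup h-h(g_kf)\bigr)\leq\sup h-h(g_k).
\]
Since $\mu$ is generating, $h(g_kf)\to\sup h>c$ for every $f$. Hence the set $D$ in (1) contains a left translate of every finite subset of $\Gamma$.

Let $P$ be a nonzero regular function on $\Sp(V)$. Its left translates span a finite-dimensional space. As $\Gamma$ is Zariski dense, there is a finite set $E\subset\Gamma$ on which no nonzero member of this space vanishes identically. So $P$ does not vanish identically on any left translate of $E$, and thus not on $D$.

(2) Suppose that the set lies in a proper Zariski closed subset $Z$. Put $c=\omega(e)/2>0$. The projection $\bigvee_{f\in\Gamma}q^f$ is central, so it equals $1$. Choose a finite set $F$ with $\omega(\bigvee_{f\in F}q^f)>1-c$. If $g\notin ZF$, then $q^fe^g=0$ for all $f\in F$, and hence $\omega(e^g)<c$. Since $\Sp(V)$ is irreducible, $ZF$ is a proper closed subset. This contradicts (1).
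\end{proof}

The use of Bessel's inequality in the next proof goes back to Bekka \cite{Bek}.

\begin{lem}\label{lem:rank2}
There are a nondegenerate four-dimensional subspace $V_0\subset V$ and an arithmetic subgroup of $\Sp(V_0)$, contained in $\Gamma$, which fixes a nonzero vector of $H$.
\end{lem}

\begin{proof}
Choose $x\neq1$ with $c=|\varphi(x)|/2>0$, and a finite set $F\subset X_a(\OO)$ with $|F|>c^{-2}$. The center of $\Sp(V)$ is trivial, so $x$ is not a scalar. Therefore $g^{-1}xga\notin Ka$ is a nonempty open condition on $g$. We apply Lemma~\ref{lem:dense}(1) to a scalar multiple of $\pi(x)$. After replacing $x$ by a conjugate, we obtain
\[
 xa\notin Ka\qquad\text{and}\qquad|\varphi(f^{-1}xf)|>c\quad\text{for all }f\in F.
\]
By Bessel's inequality, the unit vectors $\pi(f^{-1}xf)\xi$ are not pairwise orthogonal. Hence $\varphi(x')\neq0$ for some $x'=(f_1^{-1}xf_1)^{-1}(f_2^{-1}xf_2)$ with $f_1\neq f_2$. Write $f_1f_2^{-1}=X_a(r)$, where $r\neq0$. Then $x'$ is conjugate to
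\[
 x''=X_a(r)X_{a'}(r),\qquad a'=x^{-1}a\notin Ka.
\]

We claim that $x''$ has a transverse conjugate in $\Sp(V)$. The equations $\ip{u_1}a=1$ and $\ip{u_1}{a'}=0$ define an affine subspace of dimension at least two that does not contain $0$. So they have a solution $u_1\notin Ka+Ka'$. We can then choose $u_2$ with $\ip{u_2}a=0$, $\ip{u_2}{a'}=1$ and $u_2\perp u_1$. A calculation gives
\[
 \bigl(\ip{u_i}{x''u_j}\bigr)_{i,j}=\begin{pmatrix}r&r^2\ip a{a'}\\0&r\end{pmatrix}.
\]
By Witt's theorem some $g\in\Sp(V)$ takes $(a,b)$ to $(u_1,u_2)$, and then $g^{-1}x''g$ is transverse.

Thus transversality of $g^{-1}x'g$ is a nonempty open condition on $g$. We apply Lemma~\ref{lem:dense}(1) again, to a scalar multiple of $\pi(x')$ and to $F=z(W_k)$. This gives transverse conjugates $g_k\in\Gamma$ of $x'$ that satisfy the hypothesis of Proposition~\ref{prop:key}, with constant $|\varphi(x')|/2$.
\end{proof}

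\begin{lem}\label{lem:growth}
Some arithmetic subgroup of $\Sp(V)$, contained in $\Gamma$, fixes a nonzero vector of $H$.
\end{lem}

\begin{proof}
In this proof, $\OO$ denotes the ring of integers that defines the arithmetic subgroup of Lemma~\ref{lem:rank2}. We use Definition~\ref{dfn:e} for $\Gamma\leq\Sp(V)$ and $\pi$. A \emph{point} is a one-dimensional subspace of $V$, and a \emph{plane} is a totally isotropic two-dimensional subspace. For a point $p=Ku$ and a plane $L=Ku+Kw$, put
\[
 e_p=e(X_u),\qquad e_L=e(Y_{u,w}).
\]
A change of spanning vectors only rescales the parameter, by \eqref{eq:char2}, so these projections of $M$ are well defined. They obey three rules. The first follows from \eqref{eq:comm} and Lemma~\ref{lem:heis}. The other two concern abelian groups, and follow from \eqref{eq:plane} and \eqref{eq:pencil}.
\begin{enumerate}
\item[(R1)] Every $e_p$ commutes with every $e_L$. If $p\not\perp L$ and $m=L\cap p^\perp$, then $e_pe_L\leq e_me_{p+m}$.
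\item[(R2)] Let $p_1,p_2,p_3$ be distinct points of a plane $I$. The projection $f_I=e_{p_1}e_{p_2}e_{p_3}$ is dominated by $e_I$, and by $e_p$ for every point $p\subset I$.
\item[(R3)] If the planes $L,L_1,\dots,L_j$ contain $p$, their projections commute with one another. If also $L\subset L_1+\dots+L_j$, then $e_pe_{L_1}\cdots e_{L_j}\leq e_L$.
\end{enumerate}
By Lemma~\ref{lem:rank2} and Proposition~\ref{prop:known}(3), $f_{I_0}\neq0$ for any plane $I_0\subset V_0$. In particular, $e_{I_0}\neq0$.

Choose $j$ maximal such that there are a point $p$ and planes $L_1,\dots,L_j$ through $p$ with
\[
 q=e_{L_1}\cdots e_{L_j}\neq0,\qquad \dim W=j+1,\quad\text{where }W=L_1+\dots+L_j\subset p^\perp.
\]
Consider the following conditions on a plane $I$: first, $I\not\subset p^\perp$; second, if $W\neq p^\perp$, then $I\cap W=0$. They define a nonempty open set of planes. Indeed, when $W\neq p^\perp$ we can take $I=Ku+Ku'$, with $u\in p^\perp\setminus W$ and $u'\in u^\perp\setminus p^\perp$. By Lemma~\ref{lem:dense}(2), some $\Gamma$-translate $I$ of $I_0$ satisfies these conditions and has $qf_I\neq0$.

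By (R1), $qf_I$ is a projection. Fix a unit vector $\zeta$ in its range, and call a point or plane \emph{marked} if its projection fixes $\zeta$. The planes $L_i$ and $I$ are marked, and so are all points of $I$. Let $p'\subset I$ be any point not orthogonal to $p$. By (R1), the points $m_i=L_i\cap(p')^\perp$ and the planes $p'+m_i$ are marked. The $m_i$ span $W\cap(p')^\perp$, so these $j$ planes span
\[
 W'=p'+\bigl(W\cap(p')^\perp\bigr),\qquad\dim W'=j+1.
\]
Note that $W'\cap p^\perp\subset W$ and $I\cap p^\perp\neq0$. If $W\neq p^\perp$, it follows that $I\not\subset W'$. The marked planes $p'+m_1,\dots,p'+m_j,I$ would then contradict the maximality of $j$. Hence $W=p^\perp$ and $W'=(p')^\perp$. By (R3), every plane through $p'$ is marked.

Now take a second point $p''\subset I$ not orthogonal to $p$. By the same argument, $(p+p'')^\perp$ is spanned by marked points. The only point of $p+p''$ orthogonal to $p''$ is $p''$, so $p'\not\subset p+p''$. There is therefore a marked point $m\not\perp p'$.

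For a point $u\subset(p'+m)^\perp$, apply (R1) to $m$ and the plane $p'+u$. It shows that $u$ and $m+u$ are marked. By (R2), every plane in $(p'+m)^\perp$ is marked. Consequently, in a symplectic basis with $v_1\in p'$ and $v_{-1}\in m$, we have $e(x_\gamma)\zeta=\zeta$ for every root $\gamma$.

Let $\varepsilon$ be as in Lemma~\ref{lem:uniform}. Choose a nonzero ideal $\fa$ such that all elements of all $x_\gamma(\fa)$ lie in $\Gamma$ and move $\zeta$ by less than $\varepsilon$. That lemma, applied to any nonzero $y\in\fa$, completes the proof.
\end{proof}

\begin{thm}\label{thm:main}
Let $K$ be a global field of characteristic two, let $n\geq2$, and let $\Gamma\leq\Sp_{2n}(K)$ contain an arithmetic subgroup. Then $\Gamma$ is character stiff. For every generating $\mu$, the extreme points of $S_\mu(\Gamma)$ are $\delta_1$ and the normalized characters of the finite-dimensional irreducible unitary representations.
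\end{thm}

\begin{proof}
Let $\varphi\neq\delta_1$ be extreme. By Lemma~\ref{lem:growth}, there is a principal congruence subgroup $\Lambda=\Sp_{2n}(\OO,\fa)\leq\Gamma$, for some ring of integers $\OO$, such that the projection $P\in M$ onto the $\Lambda$-fixed vectors is nonzero. We claim that $PMP$ is finite-dimensional. The span of the operators $P\pi(g)P$ is weakly dense in $PMP$, so this is clear when $[\Gamma:\Lambda]<\infty$. That case covers all finite-index subgroups of $\Sp_{2n}(\F_q[t])$.

In general, this span is a homomorphic image of the Hecke algebra $\mathcal H(\Gamma,\Lambda)$, a subalgebra of $\mathcal H(\Sp_{2n}(K),\Lambda)$. By strong approximation, the latter is the restricted tensor product of the algebras $\mathcal H(\Sp_{2n}(K_v),C_v)$. Here $v$ runs over the nonzero primes of $\OO$, and $C_v$ is the closure of $\Lambda$. For $v\nmid\fa$, the factor is a spherical Hecke algebra and is commutative. For the finitely many other $v$, Bernstein's theorem \cite{Ber} bounds the dimension of the $C_v$-fixed vectors uniformly over all irreducible unitary representations of $\Sp_{2n}(K_v)$.

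The tensor product thus has a separating family of representations of dimension at most some $N$. By the Amitsur--Levitzki theorem, it satisfies the standard polynomial identity of degree $2N$. This identity is multilinear, so it passes to the weak closure $PMP$. A factor satisfying it contains no copy of $M_{N+1}(\mathbb C)$, and the claim follows.

Hence $M$ is a factor of type~I. By Proposition~\ref{prop:BA}(3), $\varphi$ is a trace and $M$ is finite. So $M$ is a matrix algebra and $\varphi$ is a normalized irreducible character. The Krein--Milman theorem now gives $S_\mu(\Gamma)=T(\Gamma)$.

Finally, $\Gamma$ is Zariski dense in a connected group whose only central element is $1$, so its nontrivial conjugacy classes are infinite. All the listed states therefore generate factors, and they are extreme by Proposition~\ref{prop:BA}(2).
\end{proof}

\section{Examples and applications}

\begin{example}
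The group $\Sp_{2n}(K)$ is simple and contains an infinite elementary abelian $2$-group. Its finite-dimensional unitary representations are therefore trivial. By Theorem~\ref{thm:main}, for every generating measure its stationary states form the segment between $\delta_1$ and the trivial character.
\end{example}

Arithmetic subgroups have property~$(T)$ by Proposition~\ref{prop:known}. This gives further consequences.

\begin{cor}\label{cor:applications}
Let $\Gamma\leq\Sp_{2n}(K)$ be arithmetic and let $\mu\in\prob(\Gamma)$ be generating.
\begin{enumerate}
\item $S_\mu(\Gamma)$ is a Bauer simplex.
\item Let $\pi$ be a unitary representation with no nonzero finite-dimensional subrepresentation, and let $x\neq1$. Then the operators
\[
 a_N=\frac1N\sum_{m=0}^{N-1}\sum_{g\in\Gamma}\mu^{*m}(g)\,\pi(g^{-1}xg)
\]
tend to $0$ in norm.
\item Every ergodic $\mu$-stationary action on a standard probability space is essentially free or is carried by a finite orbit.
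\end{enumerate}
\end{cor}

\begin{proof}
(1) We have $S_\mu(\Gamma)=T(\Gamma)$, and the trace simplex of a group with property~$(T)$ is Bauer \cite{LSV}.

(2) Otherwise there are unit vectors $\xi_N$ such that $|\ip{a_N\xi_N}{\xi_N}|$ stays away from $0$ along a subsequence. Take the $N$th Ces\`aro average of the vector state of $\xi_N$, and pass to a cluster point. This gives a stationary state that vanishes on $\ker\pi\subset C^*(\Gamma)$ but not at $x$. The stationary states vanishing on $\ker\pi$ form a closed face of $S_\mu(\Gamma)$, which thus has an extreme point other than $\delta_1$. By Theorem~\ref{thm:main}, $\pi$ weakly contains a finite-dimensional irreducible representation. By property~$(T)$ it contains that representation \cite[Theorem~1.2.5]{BHV}, a contradiction.

(3) Let $(X,\nu)$ be such an action. If it is not carried by a finite orbit, then almost every orbit is infinite, and $\pi=\int^\oplus\ell^2(\Gamma x)\,d\nu(x)$ has no nonzero finite-dimensional subrepresentation. The function $g\mapsto\nu(\operatorname{Fix}g)$ is a stationary vector state of $\pi$. By (2), it equals $\delta_1$.
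\end{proof}

We finish by showing that the characteristic matters. Let $k$ be an arbitrary local field. The group-theoretic input is the following proposition, which is proved in Section~\ref{sec:appendix}.

\begin{prop}\label{prop:pingpong}
Let $\Gamma\leq\Sp_{2n}(k)$ be a lattice without elements of order two. There is a family $\mathcal C$ of free subgroups of $\Gamma$, containing an infinite cyclic group, with the following property. For every $H\in\mathcal C$ and every finite $F\subset\Gamma$, there are $g\in\Gamma$ and $H'\in\mathcal C$ such that
\[
 H\subset H'\qquad\text{and}\qquad(gf)^{-1}H(gf)\subset H'\quad\text{for all }f\in F.
\]
\end{prop}

\begin{thm}\label{thm:negative}
Let $n\geq2$ and let $\Gamma\leq\Sp_{2n}(k)$ be a lattice without elements of order two. There is a fully supported $\mu\in\prob(\Gamma)$ such that some extreme point of $S_\mu(\Gamma)$ generates a factor of type~$\mathrm{III}$. In particular, $\Gamma$ is not character stiff.
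\end{thm}

\begin{proof}
Let $\langle x\rangle\in\mathcal C$ be infinite cyclic. By Margulis's normal subgroup theorem \cite{Mar}, the normal closure of $x$ has finite index, so it has property~$(T)$. It is therefore generated by finitely many conjugates $x_1,\dots,x_r$ of $x$, and it is not free. Fix an integer $N>3r$ and an enumeration $(a_j)_{j\geq N}$ of $\Gamma$.

Starting from $H_N=\langle x\rangle$, we define $F_j$, $g_j$ and $H_{j+1}$ inductively. Let $F_j$ consist of all products of at most $j^2$ elements of $\{a_i,g_i:N\leq i<j\}$, including the empty product. Let $g_j$ and $H_{j+1}$ be given by Proposition~\ref{prop:pingpong} for $H_j$ and $F_j$. Put
\[
 H_\infty=\bigcup_{j\geq N}H_j,\qquad
 \mu=\sum_{j\geq N}\frac N{j(j+1)}\Bigl(\Bigl(1-\frac1j\Bigr)\delta_{g_j}+\frac1j\delta_{a_j}\Bigr).
\]

A step of the $\mu$-random walk is sampled by first choosing its \emph{level} $j$, and then choosing between $g_j$ and $a_j$. The level is at least $j$ with probability $N/j$. Call $j$ a \emph{record} if the first step of level at least $j$ has level exactly $j$. This happens with probability $1/(j+1)$. Call a record $j$ \emph{bad} if one of the following occurs:
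\begin{itemize}
\item the choice made at this step is $a_j$;
\item the next step of level at least $j$ again has level $j$;
\item the next step of level at least $j$ comes more than $j^2$ steps later.
\end{itemize}
Each event has conditional probability at most $1/j$, the last by Markov's inequality. Hence a bad record occurs with probability at most $\sum_{j\geq N}3/(j(j+1))=3/N$.

If there is no bad record, every position of the walk has the form
\[
 w=g_{j_1}f_1\,g_{j_2}f_2\cdots g_{j_s}f_s,\qquad j_1<\dots<j_s,\quad f_i\in F_{j_i}.
\]
Conjugation by $g_{j_i}f_i$ takes $H_{j_i}$ into $H_{j_i+1}$, so $w^{-1}xw\in H_\infty$. The states
\[
 \varphi_m(h)=\sum_{w\in\Gamma}\mu^{*m}(w)\,1_{H_\infty}(w^{-1}hw)
\]
therefore satisfy $\varphi_m(x)\geq1-3/N$. Every finitely generated subgroup of $H_\infty$ is free, so no conjugate of $H_\infty$ contains all the $x_i$. Thus $\sum_i\varphi_m(x_i)\leq r-1$.

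A cluster point $\varphi$ of the Ces\`aro averages of the $\varphi_m$ is stationary and satisfies both inequalities. Since $r(1-3/N)>r-1$, it is not a trace. Some extreme point of $S_\mu(\Gamma)$ is then not a trace, and Proposition~\ref{prop:BA} applies.
\end{proof}

\begin{cor}\label{cor:iff}
Let $n\geq2$ and let $\fa$ be a nonzero proper ideal of $\F_q[t]$. Then $\Sp_{2n}(\F_q[t],\fa)$ is character stiff if and only if $q$ is even.
\end{cor}

\begin{proof}
For even $q$ this is Theorem~\ref{thm:main}. Let $q$ be odd. If $g\equiv1$ modulo $\fa$, then $\det(g+1)\neq0$, so $g^2=1$ implies $g=1$. The group is a lattice in $\Sp_{2n}(\F_q((t^{-1})))$, and Theorem~\ref{thm:negative} applies.
\end{proof}

\section{Appendix}\label{sec:appendix}

We prove Proposition~\ref{prop:pingpong}. Give $k^{2n}$ the Euclidean norm of a symplectic basis if $k$ is archimedean, and the maximum norm otherwise. Then $\|u\|=\max_{\|w\|=1}|\ip wu|$. For $g\in\Sp_{2n}(k)$, put
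\[
 \kappa(g)=\|{\textstyle\bigwedge^2}g\|/\|g\|^2.
\]
We have $\|g^{-1}\|=\|g\|\geq1$ and $\kappa(g^{-1})=\kappa(g)$. The singular value decomposition gives
\begin{equation}\label{eq:cartan}
 g=c_g(u_g\otimes\ell_g+E_g),\qquad|c_g|=\|g\|,\qquad\|E_g\|=\kappa(g),
\end{equation}
where $u_g$ is a unit vector and $\ell_g$ is a linear functional of norm one.

Let $\mathcal C$ consist of the finitely generated free subgroups $H\leq\Gamma$ with $\sum_{h\in H}\kappa(h)<\infty$.

\begin{lem}\label{lem:null}
If $H\in\mathcal C$, then $\inf_{h\in H}\|hv\|/\|h\|>0$ for almost every $v\in k^{2n}$.
\end{lem}

\begin{proof}
Fix a free basis of $H$, and let $s$ be a basis element or its inverse. Then $\|sh\|$ is comparable to $\|h\|$, and $\kappa(sh)$ to $\kappa(h)$. Comparing \eqref{eq:cartan} for $h$ and $sh$, we see that the projective distance between $[\ell_h]$ and $[\ell_{sh}]$ is at most $C\kappa(h)$, with $C$ independent of $h$.

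Let $r_h=C\sum_{h'}\kappa(h')$, where $h'$ runs over the reduced words ending in $h$. Each such $[\ell_{h'}]$ lies within distance $r_h$ of $[\ell_h]$. So, for each $m$, the limit points of the family $([\ell_h])_{h\in H}$ are covered by closed balls of radii $r_h$, indexed by the words of length $m$. The sum of these radii tends to $0$ as $m\to\infty$.

The kernels of the functionals in a projective ball of radius $r$ cover a part of the unit ball of measure $O(r)$. Hence almost every $v$ lies in the kernel of no limit point. Since $\kappa(h)\to0$, the lemma follows from \eqref{eq:cartan}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pingpong}]
By the Howe--Moore theorem \cite{HM}, the action on $\Sp_{2n}(k)/\Gamma$ is mixing. So, for every identity neighborhood $U$, the set $UgU$ meets $\Gamma$ once $\|g\|$ is large. Applying this to $\operatorname{diag}(t,1,\dots,1,t^{-1})$, we find $x\in\Gamma$ with a scalar multiple close to a rank-one projection. It has a simple dominant eigenvalue, so $\kappa(x^j)$ decays exponentially in $|j|$. Thus $\langle x\rangle\in\mathcal C$.

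Now let $H\in\mathcal C$ and let $F\subset\Gamma$ be finite. Since $H'$ is to contain $H$, we may assume that $1\in F$ and that the cosets $fH$, for $f\in F$, are distinct. The set $\mathcal Y=FHF^{-1}$ is closed under inversion, and $\sum_{y\in\mathcal Y}\kappa(y)<\infty$.

Let $y\in\Gamma$. If the quadratic form $v\mapsto\ip{yv}v$ vanishes identically, polarization gives $y=y^{-1}$, and hence $y=1$ by hypothesis. Together with Lemma~\ref{lem:null}, this lets us choose a unit vector $v$ such that
\[
 \inf_{y\in\mathcal Y}\|yv\|/\|y\|>0\qquad\text{and}\qquad
 \ip{yv}v\neq0\quad\text{for all }y\in\mathcal Y\setminus\{1\}.
\]
Suppose that $c_y^{-1}y\to u\otimes\ell$ along a sequence of distinct elements of $\mathcal Y$, with $u$ and $\ell$ of norm one. Then
\[
 |\ell(v)|=\lim\frac{\|yv\|}{\|y\|}>0,\qquad
 |\ip uv|=\lim\frac{\|y^{-1}v\|}{\|y\|}>0,
\]
and $|\ip{yv}v|/\|y\|$ tends to their product. By compactness, there is $0<\delta\leq\frac12$ with
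\begin{equation}\label{eq:generic}
 \|yv\|\geq2\delta\|y\|\quad(y\in\mathcal Y),\qquad
 |\ip{yv}v|\geq2\delta\|y\|\quad(y\in\mathcal Y\setminus\{1\}).
\end{equation}

Define $Aw=\ip wv v$, so that $1+tA\in\Sp_{2n}(k)$ has inverse $1-tA$. Let $0<\eta<\delta^2/2$. By mixing, there are $g\in\Gamma$ and $t\in k$ with
\[
 |t|>1/\eta,\qquad\|t^{-1}g^{\pm1}\mp A\|<\eta.
\]
Since $A$ has rank one, $\|\bigwedge^2g^{\pm1}\|\leq C\eta|t|^2$, with $C$ independent of $\eta$.

Let $H'$ be generated by $H$ and the groups $(gf)^{-1}H(gf)$. A reduced word in the free product of these groups, unless it lies in $H$, can be written as
\[
 w=y_0\,g^{-1}\,y_1\,g\,y_2\cdots g^{-1}\,y_{2m-1}\,g\,y_{2m},\qquad m\geq1,\quad y_i\in\mathcal Y.
\]
Here $y_i\neq1$ for $0<i<2m$, because the cosets $fH$ are distinct.

Let $D=\{z:\|z-v\|\leq\delta\}$. Suppose that $y\in\mathcal Y$, $\|z\|\leq2$ and $|\ip{yz}v|\geq\delta\|y\|$. The choice of $\eta$ then gives
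\[
 g^{\pm1}yz\in cD\qquad\text{for a scalar $c$ with }|c|\geq\delta|t|\,\|y\|.
\]
By \eqref{eq:generic}, this applies to every $z\in D$ when $y\neq1$. It also applies to $y_{2m}$ and a suitable unit vector $z$, since $\|y_{2m}^{-1}v\|\geq2\delta\|y_{2m}\|$. Finally, $\|y_0z\|\geq\delta\|y_0\|$ for $z\in D$. Reading $w$ from right to left, we obtain
\[
 \|w\|\geq\delta^{2m+1}|t|^{2m}\prod_{i=0}^{2m}\|y_i\|,
 \qquad\text{and hence}\qquad
 \kappa(w)\leq\delta^{-4m-2}(C\eta)^{2m}\prod_{i=0}^{2m}\kappa(y_i).
\]
For small $\eta$, the first bound shows that $w\neq1$. So $H'$ is the free product of the given groups, and is a finitely generated free group. The second bound gives
\[
 \sum_{w\in H'\setminus H}\kappa(w)\leq
 \sum_{m\geq1}\delta^{-4m-2}(C\eta)^{2m}\Bigl(\sum_{y\in\mathcal Y}\kappa(y)\Bigr)^{2m+1},
\]
which is finite for small $\eta$. Therefore $H'\in\mathcal C$.
\end{proof}

\end{document}
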